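\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cN{{\mathcal N}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\HH{{\mathbb H}}
\newcommand\eps{\varepsilon}

\title{On large blow-ups in dense hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The blow-up $\cH(t)$ of a $k$-uniform hypergraph $\cH$ has $t$ copies of each vertex of $\cH$. We prove that if an $n$-vertex $k$-graph has a positive density of copies of $\cH$, then it contains $\cH(t)$ with $t=\Omega((\log n)^{1/(k-1)})$. This is best possible and solves a problem of R\"odl and Schacht. It follows that every coloring of the $k$-subsets of an $n$-set with boundedly many colors has an almost monochromatic set of size $\Omega((\log n)^{1/(k-1)})$, which answers a question of Erd\H os in every uniformity. The method also proves a conjecture of Conlon, Fox and Sudakov on $k$-graphs with a forbidden induced subhypergraph, and a Bollob\'as--Erd\H os theorem for expansions.
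\end{abstract}

\section{Introduction}

The Erd\H os--Stone theorem \cite{est} says that a graph whose density exceeds the Tur\'an density of $K_h$ by a constant contains a complete $h$-partite graph with large parts. Bollob\'as and Erd\H os \cite{be} showed that the parts can have order $\Omega(\log n)$, where $n$ is the number of vertices. Nikiforov \cite{n1,n2} found the reason behind this: for every $h$-vertex graph $H$, any $\Omega(n^h)$ copies of $H$ already force a blow-up of $H$ with parts of order $\Omega(\log n)$.

We study the same problem for $k$-uniform hypergraphs, or $k$-graphs. Throughout the paper $h\ge k\ge 2$, $\cH$ is a $k$-graph on $[h]=\{1,\dots,h\}$, $K_h^k$ is the complete $k$-graph on $[h]$, and logarithms are natural. The \textit{blow-up} $\cH(t_1,\dots,t_h)$ has disjoint vertex classes $A_1,\dots,A_h$ with $|A_i|=t_i$. Its hyperedges are the sets that consist of one vertex from each $A_i$ with $i\in S$, for some $S\in E(\cH)$. We write $\cH(t)$ if every $t_i$ equals $t$. Let $\cN(\cH,\cG)$ be the number of copies of $\cH$ in $\cG$.

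Suppose that $\cG$ has $n$ vertices and $\cN(\cH,\cG)=\Omega(n^h)$. A theorem of Erd\H os \cite{e64}, applied to the $h$-graph formed by the copies of $\cH$, gives $\cH(t)$ with $t=\Omega((\log n)^{1/(h-1)})$. Random $k$-graphs show that one cannot hope for more than $O((\log n)^{1/(k-1)})$. R\"odl and Schacht \cite{rs} asked whether the latter is the truth and obtained partial results. To our knowledge, the problem was open already for $\cH=K_4^3$. We solve it for every $\cH$.

\begin{thm}\label{main}
There is $c=c(h)>0$ such that every $n$-vertex $k$-graph $\cG$ with $\cN(\cH,\cG)\ge\gamma n^h$ contains $\cH(t)$ for each positive integer $t\le c(\gamma\log n)^{1/(k-1)}$.
\end{thm}

This is the balanced case of the next theorem, which covers all class sizes.

\begin{thm}\label{main2}
There is $C=C(h)$ with the following property. Let $\gamma>0$, let $1\le t_1\le\dots\le t_h$ and put $\Pi=t_{h-k+1}\cdots t_{h-1}$. If $n\ge t_he^{C\Pi/\gamma}$, then every $n$-vertex $k$-graph $\cG$ with $\cN(\cH,\cG)\ge\gamma n^h$ contains $\cH(t_1,\dots,t_h)$.
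\end{thm}

For $\cH=K_h^k$ and a fixed small $\gamma$, this is sharp up to the constant in the exponent. Indeed, in the random $k$-graph of density $1/2$ the expected number of copies of $K_k^k(t_{h-k+1},\dots,t_h)$ is at most $(en/t_h)^{kt_h}2^{-\Pi t_h}$. This is at most $2^{-kt_h}$ when $t_h\le n\le t_h2^{\Pi/k}/(2e)$.

Our first application is to a problem of Erd\H os \cite{e90}. For $0\le\alpha<1/2$, let $F^{(k)}(n,\alpha)$ be the smallest $m$ for which the $k$-subsets of an $n$-set can be $2$-colored so that every set $X$ with $|X|\ge m$ contains more than $\alpha\binom{|X|}{k}$ sets of each color. For $\alpha=0$ this is the inverse of the Ramsey function. For $\alpha$ close to $1/2$ it has order $(\log n)^{1/(k-1)}$. Erd\H os offered 500 dollars for deciding whether the order of magnitude changes gradually or in jumps, and he guessed that the only jump is at $\alpha=0$. Conlon, Fox and Sudakov \cite{cfs2} proved that there is no other jump when $k=3$. For $k\ge4$ they obtained a lower bound $(\log n)^{\delta}$, where $\delta$ tends to $0$ with $\alpha$.

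\begin{thm}\label{erdos}
For all $k,q\ge2$ and $\eps>0$ there is $c>0$ such that the following holds for sufficiently large $n$. In every $q$-coloring of the $k$-subsets of an $n$-set, some set of $s\ge c(\log n)^{1/(k-1)}$ vertices contains at least $(1-\eps)\binom sk$ sets of the same color. Consequently,
\[F^{(k)}(n,\alpha)=\Theta\big((\log n)^{1/(k-1)}\big)\qquad\text{for every fixed }0<\alpha<1/2.\]
\end{thm}

For $k\ge4$ the stepping-up lemma (see \cite{grs}) gives $F^{(k)}(n,0)=O(\log\log n)$. Thus in these cases there is exactly one jump, and it is where Erd\H os expected it.

Larger homogeneous structures appear if an induced subhypergraph is forbidden. Conlon, Fox and Sudakov \cite{cfs3} proved part \textbf{(i)} of the next theorem for $k=3$ and conjectured it for every $k$. Part \textbf{(ii)} is a hypergraph version of a theorem of R\"odl \cite{r}. Amir, Shapira and Tyomkyn \cite{ast} proved it for $k=3$.

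\begin{thm}\label{induced}
Let $k\ge3$ and $0<\eps<1$. There are $\delta=\delta(\cH)>0$ and $c=c(\cH,\eps)>0$ such that the following hold for every $k$-graph $\cG$ on $n$ vertices with no induced copy of $\cH$, provided $n$ is sufficiently large.

\textbf{(i)} $\cG$ or its complement contains $K_k^k(t)$ with $t\ge(\log n)^{1/(k-1)+\delta}$.

\textbf{(ii)} Some set of at least $c(\log n)^{1/(k-2)}$ vertices induces a $k$-graph of density at most $\eps$ or at least $1-\eps$.
\end{thm}

The exponent in \textbf{(ii)} is optimal, as we explain after the proof.

Our next application uses an idea from the study of expansions. For $r\ge k$, the \textit{expansion} $\cF^{(r)+}$ of a $k$-graph $\cF$ is the $r$-graph in which each hyperedge of $\cF$ receives $r-k$ new vertices of its own; see \cite{mv,zzy}. Gerbner \cite{g} replaced an $r$-graph by its heavy shadow, the hypergraph of those small sets that have many extensions. Structures in the heavy shadow can be expanded greedily, and so the Tur\'an problem for the expansion of a graph becomes a problem of counting cliques in a lower uniformity.

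For Theorem \ref{main2} we go in the opposite direction, from $\cG$ up to the $h$-graph of copies of $\cH$, which is determined by its $k$-uniform shadow. Its trace on $h$ classes of size $t$ is therefore described by $O(t^k)$ bits instead of $t^h$. The new step is an entropy inequality (Theorem \ref{entropy}) that turns this saving into large complete $h$-partite subhypergraphs. Going down to the heavy shadow then gives the following result, where $\pi$ denotes the Tur\'an density.

\begin{thm}\label{expan}
For every $\cH$ with at least one hyperedge, $r\ge k$ and $\eps>0$ there is $c>0$ such that the following holds for sufficiently large $n$. Every $n$-vertex $r$-graph with at least $(\pi(\cH^{(r)+})+\eps)\binom nr$ hyperedges contains $\cH(t)^{(r)+}$ with $t=\lfloor c(\log n)^{1/(k-1)}\rfloor$.
\end{thm}

The case $r=k$ extends the Bollob\'as--Erd\H os theorem to all hypergraphs. The order of $t$ is optimal whenever $\pi(\cH^{(r)+})+\eps<1$, as shown by the $r$-cliques of a random $k$-graph of constant density close to $1$.

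A greedy embedding also lets us replace the blow-up by a much larger sparse hypergraph. Two vertices are \textit{neighbors} if some hyperedge contains both.

\begin{thm}\label{sparse}
There is $C=C(h)$ with the following property. Let $\cF$ be an $m$-vertex subhypergraph of a blow-up of $\cH$ in which every vertex has at most $D$ neighbors, where $D\ge1$. If $n\ge me^{CD^{k-1}/\gamma}$, then every $n$-vertex $k$-graph $\cG$ with $\cN(\cH,\cG)\ge\gamma n^h>0$ contains $\cF$.
\end{thm}

In particular, the $q$-color Ramsey number of such an $\cF$ is at most $2^{O(D^{k-1})}m$ for fixed $h$ and $q$. In the bound of Conlon, Fox and Sudakov \cite{cfs1}, the power of $D$ in the exponent grows with $h$.

The comparisons above are with the strongest results known to us. Where a statement allows $k=2$, this is only because the proof is the same; our contribution concerns $k\ge3$.

\section{Hypergraphs determined by their shadows}

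Let $V$ be a set of $n$ vertices. The \textit{density} of $\cK\subseteq V^h$ is $|\cK|/n^h$. We say that $\cK$ is \textit{$p$-determined} if it is an intersection of sets each of which depends on at most $p$ coordinates. Equivalently, a tuple belongs to $\cK$ if and only if, for every $p$-set $S\subseteq[h]$, its projection to $S$ belongs to the projection of $\cK$ to $S$. For example, the embeddings of $\cH$ into a $k$-graph on $V$ form a $k$-determined set, since injectivity is a condition on pairs of coordinates.

A \textit{$t$-box} is an array $(x_{i,j})_{i\in[h],\,j\in[t]}$ of vertices, not necessarily distinct. Its $i$th \textit{row} is $(x_{i,1},\dots,x_{i,t})$. For $\omega\in[t]^h$ we put $x_\omega=(x_{1,\omega_1},\dots,x_{h,\omega_h})$. The \textit{trace} of $\cK$ on the box is
\[\Omega_\cK=\{\omega\in[t]^h: x_\omega\in\cK\},\]
and the box is \textit{full} if $\Omega_\cK=[t]^h$. In a \textit{random} $t$-box the $ht$ entries are independent and uniform in $V$. For $f:V^h\to[0,\infty)$ let
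\[\|f\|=\Big(\EE\prod_{\omega\in[t]^h}f(x_\omega)\Big)^{1/t^h}.\]

The following inequality is well known. It is a form of the Gowers--Cauchy--Schwarz inequality (see \cite{cl}) and an analogue of the chessboard estimate of statistical physics \cite{fils}.

\begin{lemma}\label{holder}
For any functions $f_\omega:V^h\to[0,\infty)$, $\omega\in[t]^h$, we have $\EE\prod_\omega f_\omega(x_\omega)\le\prod_\omega\|f_\omega\|$.
\end{lemma}

\begin{proof}
Fix $i\in[h]$ and condition on all rows but the $i$th. The conditional expectation of the product is $g_1\cdots g_t$, where $g_j$ is the expectation of $\prod_{\omega:\,\omega_i=j}f_\omega(x_\omega)$ over $x_{i,j}$. By H\"older's inequality, $\EE\, g_1\cdots g_t\le\prod_j(\EE\, g_j^t)^{1/t}$. Moreover, $\EE\, g_j^t=\EE\prod_\omega f_{\omega'}(x_\omega)$, where $\omega'$ is obtained from $\omega$ by changing its $i$th coordinate to $j$. This expression has the original form, but now the function placed at $\omega$ does not depend on $\omega_i$. Applying this step for $i=1,\dots,h$ in turn gives the statement.
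\end{proof}

We write $\HH$ for Shannon entropy. The weight $w$ in the next theorem is needed only for Theorem \ref{induced} \textbf{(ii)}.

\begin{thm}\label{entropy}
Let $\cK\subseteq V^h$ have density $\gamma>0$. A random $t$-box is full with probability at least $\exp(-\HH(\Omega_\cK)/\gamma)$. More generally, let $w:\cK\to\mathbb R$ have average $\bar w$, and for a full box let $W=t^{-h}\sum_\omega w(x_\omega)$. Then
\[\EE\big[\mathbf 1_{\rm full}\,e^{-W}\big]\ge\exp\big(-\HH(\Omega_\cK)/\gamma-\bar w\big).\]
\end{thm}

\begin{proof}
Let $f=e^{-w/t^h}$ on $\cK$ and $f=0$ elsewhere. The left-hand side is $Q=\|f\|^{t^h}$, which is positive as $\cK\ne\emptyset$. Write $\Omega=\Omega_\cK$ and $U=t^{-h}\sum_{\omega\in\Omega}w(x_\omega)$. Each $x_\omega$ is uniform in $V^h$, hence $\EE|\Omega|=\gamma t^h$ and $\EE U=\gamma\bar w$.

Consider a set $A\subseteq[t]^h$ with $p_A=\PP(\Omega=A)>0$. We apply Lemma \ref{holder} with $f_\omega=f$ for $\omega\in A$ and $f_\omega=1$ otherwise, and then Jensen's inequality. This gives
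\[Q^{|A|/t^h}\ge\EE\prod_{\omega\in A}f(x_\omega)\ge p_A\,\EE\big[e^{-U}\mid\Omega=A\big]\ge p_A\exp\big(-\EE[U\mid\Omega=A]\big).\]
Take logarithms, multiply by $p_A$ and sum over $A$. We obtain $\gamma\log Q\ge-\HH(\Omega)-\gamma\bar w$, as required. The first statement is the case $w=0$.
\end{proof}

\begin{corollary}\label{count}
If $\cK\subseteq V^h$ is $p$-determined, then $\HH(\Omega_\cK)\le\binom hpt^p$. If moreover its density is at least $\gamma>0$, then a random $t$-box is full with probability at least $\exp(-\binom hpt^p/\gamma)$.
\end{corollary}

\begin{proof}
For each $p$-set $S$ of rows and each choice of one entry from each of these rows, record whether the chosen tuple lies in the projection of $\cK$ to $S$. These $\binom hpt^p$ bits determine $\Omega_\cK$. The second statement follows from Theorem \ref{entropy}.
\end{proof}

To obtain a blow-up, it remains to bring the rows to the required sizes and to make sure that they contain enough distinct vertices.

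\begin{proof}[Proof of Theorem \ref{main2}]
Let $\cK$ be the set of embeddings of $\cH$ into $\cG$. It is $k$-determined and has density at least $\gamma$. Put $t=t_{h-k+1}$ and
\[\lambda_0=\binom hk\frac{t^{k-1}}{\gamma},\qquad\lambda_i=4\lambda_{i-1}\max\{1,t_i/t\}\quad(1\le i\le h-1).\]
Then $1\le\lambda_0\le\dots\le\lambda_{h-1}=4^{h-1}\binom hk\Pi/\gamma$. Let $X_1,\dots,X_h$ be the sets of entries in the rows of a random $t$-box. We will choose sets $A_1,\dots,A_{h-1}$ with $|A_i|\ge t_i$ so that for $0\le i\le h-1$,
\begin{equation}\label{step}
\PP\big(A_1\times\dots\times A_i\times X_{i+1}\times\dots\times X_h\subseteq\cK\big)\ge e^{-\lambda_it}.
\end{equation}
For $i=0$ this is Corollary \ref{count}.

Assume that $A_1,\dots,A_{i-1}$ have been chosen, where $1\le i\le h-1$. Let $d$ be the proportion of vertices $z$ with $A_1\times\dots\times A_{i-1}\times\{z\}\times X_{i+1}\times\dots\times X_h\subseteq\cK$. This is a function of $X_{i+1},\dots,X_h$, and \eqref{step} for $i-1$ says that $\EE\, d^t\ge e^{-\lambda_{i-1}t}$. Let $s=2\max\{t,t_i\}$. By convexity, $\EE\, d^s\ge e^{-\lambda_{i-1}s}$. In other words, if the $i$th row has $s$ random entries, then the product lies in $\cK$ with probability at least $e^{-\lambda_{i-1}s}$.

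The probability that these $s$ entries take at most $s/2$ distinct values is at most
\[\binom{n}{s/2}\Big(\frac{s}{2n}\Big)^s\le\Big(\frac{s^2}{n}\Big)^{s/2}\le\frac12e^{-\lambda_{i-1}s}.\]
Here we used $n\ge2s^2e^{2\lambda_{i-1}}$, which holds for large $C$ because $s\le2\Pi$. Therefore we can fix the $s$ entries so that they take more than $s/2\ge t_i$ values, and the conditional probability that the product lies in $\cK$ is at least $\frac12e^{-\lambda_{i-1}s}\ge e^{-2\lambda_{i-1}s}=e^{-\lambda_it}$. Let $A_i$ be the set of these values.

Finally, let $A_h$ be the set of all $z$ with $A_1\times\dots\times A_{h-1}\times\{z\}\subseteq\cK$. By \eqref{step} for $i=h-1$, we have $|A_h|\ge e^{-\lambda_{h-1}}n\ge t_h$. The sets $A_1,\dots,A_h$ are pairwise disjoint, since every tuple in $\cK$ has distinct coordinates. Hence they contain the classes of the desired blow-up.
\end{proof}

Theorem \ref{main} follows with $c=1/(C+1)$, because then $\log t+Ct^{k-1}/\gamma\le(C+1)t^{k-1}/\gamma\le\log n$.

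\section{Proofs of the applications}

We begin with the problem of Erd\H os. The reduction to blow-ups is the one used in \cite{cfs2}.

\begin{proof}[Proof of Theorem \ref{erdos}]
Choose $h\ge k$ with $\binom k2/h\le\eps$, and let $R$ be the $q$-color Ramsey number of $K_h^k$. Every $R$-set contains a monochromatic $h$-set, so there are at least $\binom nh/\binom Rh\ge(n/R)^h$ monochromatic $h$-sets. Thus some color has at least $n^h/(qR^h)$ copies of $K_h^k$. By Theorem \ref{main}, this color contains $K_h^k(t)$ with $t=\Omega((\log n)^{1/(k-1)})$. A random $k$-subset of these $ht$ vertices has two vertices in the same class with probability at most $\binom k2/h\le\eps$. This proves the first statement, and with $\eps=\alpha$ it gives the lower bound on $F^{(k)}(n,\alpha)$.

For the upper bound take a random $2$-coloring. By Hoeffding's inequality, a given $s$-set has at most $\alpha\binom sk$ sets of some color with probability at most $2\exp(-2(1/2-\alpha)^2\binom sk)$. This is less than $n^{-2s}$ if $s$ is at least a sufficiently large multiple of $(\log n)^{1/(k-1)}$, and the union bound applies.
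\end{proof}

For Theorem \ref{induced} we need a simple estimate. Order the $ht$ positions of a box, and call an entry \textit{repeated} if it equals an earlier one. Given the earlier entries of a random box, an entry is repeated with probability at most $ht/n$. Hence for fixed $h$ and $\zeta>0$, for $t\le\log n$ and sufficiently large $n$,
\begin{equation}\label{repeat}
\PP(\text{at least $\zeta t$ entries are repeated})\le2^{ht}(ht/n)^{\zeta t}\le n^{-\zeta t/2}.
\end{equation}
For a tuple $x$ of vertices of $\cG$ and a $k$-set $S$ of coordinates, let $Y_S(x)=1$ if $\{x_i:i\in S\}$ is a hyperedge of $\cG$, and $Y_S(x)=0$ otherwise.

In part \textbf{(i)} we first find, as in \cite{cfs3}, a $(k-1)$-determined set on which $\cG$ is almost complete or almost empty. We then use that a very biased bit has small entropy.

\begin{proof}[Proof of Theorem \ref{induced} \textbf{(i)}]
Let $a=\binom hk$ and let $S_1,\dots,S_a$ be the $k$-subsets of $[h]$. Put
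\[t=\big\lfloor(\log n)^{1/(k-1-1/(2a))}\big\rfloor\le\log n,\qquad\rho=t^{-1/a}.\]
We may assume $\rho\le1/4$. Call $x\in V^h$ \textit{correct on} $S$ if $Y_S(x)$ equals the indicator of $S\in E(\cH)$. Let $\cK_j$ be the set of tuples that are correct on $S_1,\dots,S_j$, so $\cK_0=V^h$. There is no induced copy of $\cH$, thus every tuple in $\cK_a$ has two equal coordinates. The density of $\cK_a$ is therefore at most $h^2/n<\rho^a$. Let $j\ge1$ be the smallest index such that the density of $\cK_j$ is less than $\rho^j$. Then $\cK_{j-1}$ has density at least $\rho^{a-1}$, and $|\cK_j|<\rho|\cK_{j-1}|$.

Fixing the coordinates outside $S_j$ turns $\cK_{j-1}$ and $\cK_j$ into subsets $\cA\supseteq\cB$ of $V^k$, with densities $\alpha$ and $\beta$, say. The average of $\alpha-\beta/(2\rho)$ over all ways of fixing is at least $\rho^{a-1}/2$. Hence we can fix the coordinates so that $\alpha\ge\rho^{a-1}/2$ and $\beta\le2\rho\alpha$. The set $\cA$ is $(k-1)$-determined, because $|S_i\cap S_j|\le k-1$ for $i<j$.

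Let $\cK=\cA\setminus\cB$, which has density at least $\alpha/2$, and consider a random $t$-box with $k$ rows. Write $\eta$ for the binary entropy function. By subadditivity of entropy and Corollary \ref{count},
\[\HH(\Omega_\cK)\le\HH(\Omega_\cA)+\sum_{\omega\in[t]^k}\HH\big(\mathbf 1_{x_\omega\in\cB}\mid\mathbf 1_{x_\omega\in\cA}\big)\le kt^{k-1}+t^k\alpha\,\eta(2\rho).\]
Let $P$ be the probability that the box is full for $\cK$. Theorem \ref{entropy} gives
\[\log(1/P)\le4kt^{k-1}\rho^{1-a}+2t^k\eta(2\rho)=O(t^{k-1/a}\log t)=o(t\log n).\]
By \eqref{repeat} with $\zeta=1/2$, some full box has fewer than $t/2$ repeated entries. The remaining entries of its rows form $k$ disjoint sets, each of size more than $t/2$. Every tuple in their product is incorrect on $S_j$, so either all these tuples are hyperedges or none is. Thus any $\delta$ with $0<\delta<1/(k-1-1/(2a))-1/(k-1)$ works.
\end{proof}

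For part \textbf{(ii)} we need one $(k-1)$-determined set on which many $k$-sets of coordinates are almost homogeneous at the same time. We obtain it by conditioning on the links of random vertices, a standard substitute for hypergraph regularity (see for example \cite{at}).

\begin{prop}\label{cell}
For $\ell\ge h$ and $0<\rho<1/2$ there are $R$ and $\gamma>0$ such that the following holds for sufficiently large $n$. If the $n$-vertex $k$-graph $\cG$ has no induced copy of $\cH$, then there are a $(k-1)$-determined set $\cK\subseteq V^R$ of density at least $\gamma$, an $\ell$-set $L\subseteq[R]$ and $b\in\{0,1\}$ such that a uniformly random $x\in\cK$ satisfies $\PP(Y_S(x)\ne b)\le\rho$ for every $k$-set $S\subseteq L$.
\end{prop}

\begin{proof}
Let $R$ be the $3$-color Ramsey number of $K_\ell^k$. Put $\xi=\rho^{\binom hk}$ and $\nu=\xi^2/(32\binom Rk)$. Let $x_1,\dots,x_R,u_1,u_2,\dots$ be independent uniform vertices, and let $Y=(Y_S)$, where $Y_S=Y_S(x)$ and $S$ runs over the $k$-subsets of $[R]$. For $m\ge0$ and $T\subseteq[R]$, let $Z_{m,T}$ record the following data:
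\begin{itemize}
\item the values of $u_1,\dots,u_m$;
\item for any $k$ of the variables $u_1,\dots,u_m$ and $x_i$ $(i\in T)$ that include at least one $u_j$, whether their values form a hyperedge.
\end{itemize}
The number $g(m)=\HH(Y_S\mid Z_{m,S})$ lies in $[0,1]$ and does not depend on $S$. By telescoping, there is $m\le R/\nu$ with $g(m)-g(m+R-k)\le\nu$. Let $Z=Z_{m,[R]}$.

We have $\HH(Y_S\mid Z)\le g(m)$. Also $\HH(Y_S\mid Z,(Y_{S'})_{S'\ne S})\ge g(m+R-k)$, since treating the $x_i$ with $i\notin S$ as $R-k$ further variables $u_j$ reveals $Z$ and every $Y_{S'}$ with $S'\neq S$. The chain rule now gives
\[\sum_S\HH(Y_S\mid Z)-\HH(Y\mid Z)\le\binom Rk\nu=\frac{\xi^2}{32}.\]
The left-hand side is the expected relative entropy of the conditional law of $Y$ given $Z$ with respect to the product of its marginals. By the inequalities of Markov and Pinsker, with probability at least $3/4$ these two laws are at total variation distance at most $\xi/4$.

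Given the value of $Z$, the tuple $x$ is uniform on a $(k-1)$-determined subset of $V^R$. For fixed $u_1,\dots,u_m$, these subsets partition $V^R$ into at most $N=2^{(R/\nu+R)^k}$ classes. Thus with probability at least $3/4$ the class of $x$ has density at least $\gamma=1/(4N)$. Fix a value of $Z$ with both properties, let $\cK$ be the corresponding class, and from now on let $x$ be uniform in $\cK$.

Color each $k$-set $S\subseteq[R]$ according to whether $\PP(Y_S=1)$ is less than $\rho$, more than $1-\rho$, or neither. Let $L$ be a monochromatic $\ell$-set. We are done unless it has the third color. In that case identify $h$ elements of $L$ with $V(\cH)$. Under the product law, the variables $Y_S$ on these coordinates describe $\cH$ with probability at least $\xi$. Under the true law this probability is at least $3\xi/4$. On the other hand, $x$ has two equal coordinates with probability at most $R^2/(\gamma n)<\xi/4$. So $\cG$ has an induced copy of $\cH$, a contradiction.
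\end{proof}

\begin{proof}[Proof of Theorem \ref{induced} \textbf{(ii)}]
Let $\rho=\eps/8$, choose $\ell\ge h$ with $\binom k2/\ell\le\rho$, and apply Proposition \ref{cell}. Let $t=\lfloor c(\log n)^{1/(k-2)}\rfloor$ and $B=\binom R{k-1}t^{k-1}/\gamma\ge1$, where the constant $c\le1$ is so small that $n^{-\rho t/2}\le e^{-3B}$.

For $x\in\cK$, let $w_0(x)$ be the proportion of $k$-sets $S\subseteq L$ with $Y_S(x)\ne b$. Its average over $\cK$ is at most $\rho$. For a full $t$-box with $R$ rows, let $W_0$ be the average of $w_0(x_\omega)$ over all $\omega$. Theorem \ref{entropy} with $w=Bw_0/\rho$ and Corollary \ref{count} give
\[\EE\big[\mathbf 1_{\rm full}\,e^{-BW_0/\rho}\big]\ge e^{-2B}.\]
The boxes with $W_0>3\rho$ contribute at most $e^{-3B}$ to the left-hand side. By \eqref{repeat}, so do the boxes with at least $\rho t$ repeated entries. As $2e^{-3B}<e^{-2B}$, some full box has $W_0\le3\rho$ and fewer than $\rho t$ repeated entries.

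Consider the $\ell t$ positions in the rows indexed by $L$. Call a $k$-set of these positions \textit{wrong} if the indicator that its entries form a hyperedge differs from $b$. At most $\rho\binom{\ell t}k$ of the $k$-sets meet some row twice, and the proportion of wrong sets among the others is $W_0$. Thus at most $4\rho\binom{\ell t}k$ sets are wrong. Deleting the repeated entries leaves $s\ge(\ell-\rho)t$ distinct vertices. Since $(1-\rho/\ell)^k\ge1-\rho$, we have $\binom sk\ge\frac12\binom{\ell t}k$ for large $n$. Hence at most $\eps\binom sk$ of the $k$-subsets of these $s$ vertices are wrong, as required.
\end{proof}

The exponent $1/(k-2)$ is optimal, by a construction of the type used in \cite{r,ast}. Take a random $(k-1)$-graph of density $1/2$, and let $\cG$ consist of the $k$-sets that contain an odd number of its hyperedges. Every $(k+1)$-set spans an even number of hyperedges of $\cG$, so $\cG$ has no induced copy of the $k$-graph with $k+1$ vertices and one hyperedge. By the bounded differences inequality, a given $s$-set has density outside $[1/4,3/4]$ with probability $\exp(-\Omega(s^{k-1}))$. So with high probability all such sets have size $O((\log n)^{1/(k-2)})$.

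Next we turn to expansions. Here we follow the heavy shadow argument of \cite{g}, with a threshold that grows with $n$.

\begin{proof}[Proof of Theorem \ref{expan}]
Let $\cG$ be the given $r$-graph and let $v$ be the number of vertices of $\cH^{(r)+}$. By the supersaturation theorem \cite{esi}, exceeding the Tur\'an density by $\eps$ gives at least $\gamma n^v$ embeddings of $\cH^{(r)+}$ into $\cG$, for a constant $\gamma>0$. If $r=k$, then Theorem \ref{main} finishes the proof, so let $r>k$.

Put $\beta=\gamma/(2r!|E(\cH)|)$. Call a $k$-set \textit{heavy} if it lies in at least $\beta n^{r-k}$ hyperedges of $\cG$, and let $\cG_k$ be the $k$-graph of heavy sets. At most $r!\beta n^v$ embeddings map a given hyperedge of $\cH$ to a set that is not heavy. Hence at least $\gamma n^v/2$ embeddings map $\cH$ into $\cG_k$, and so $\cN(\cH,\cG_k)\ge\gamma n^h/(2h!)$. By Theorem \ref{main}, $\cG_k$ contains $\cH(t)$ with $t$ as in the statement.

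We extend the hyperedges of this copy one at a time. At most $vt^k$ vertices are ever in use. So at most $vt^kn^{r-k-1}<\beta n^{r-k}$ of the hyperedges through the current heavy set contain a used vertex outside that set, and an extension by new vertices is always available.
\end{proof}

The last proof applies dependent random choice \cite{fs} to a random full box. The embedding at its end is the usual one for that method, as in \cite{cfs1}.

\begin{proof}[Proof of Theorem \ref{sparse}]
We may assume that $\cF$ has no isolated vertices. Let $\tau(v)\in[h]$ be the index of the class that contains $v\in V(\cF)$. A \textit{face} is a subset of a hyperedge of $\cF$; note that $\tau$ is injective on every face. Order $V(\cF)$ arbitrarily. Let $N_v$ be the set of neighbors of $v$ that precede $v$, and let $L_v$ be the family of sets $S\subseteq N_v$ for which $S\cup\{v\}$ is a face. The \textit{type} of $v$ consists of $\tau(v)$, the restriction of $\tau$ to $N_v$, and $L_v$, where $N_v$ is identified with $\{1,\dots,|N_v|\}$. There are at most $M=(h+1)^{D+1}2^{(D+1)^{k-1}}$ types.

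Let $\cK$ be the set of embeddings of $\cH$ into $\cG$, and put
\[t=2D,\qquad P=\exp\Big(-\binom hk\frac{t^k}{\gamma}\Big),\qquad\beta=\frac{(P/M)^{1/D}}{4D},\qquad\theta=\frac{\beta}{2D}.\]
For large $C$ we have $\log(2/\beta)\le CD^{k-1}/\gamma$, hence $\beta n\ge2m$.

Take a random $t$-box. A map $y$ from a face $S$ to $V$ \textit{fits} if the following holds for every $\omega$: replacing coordinate $\tau(u)$ of $x_\omega$ by $y(u)$ for all $u\in S$ gives a tuple in $\cK$. The empty map fits exactly when the box is full. If $S$ is a hyperedge and $y$ fits, then $y(S)$ is a hyperedge of $\cG$.

For $y:N_v\to V$, let $C_v(y)$ be the set of vertices $z$ such that for every $S\in L_v$, the map $y|_S$ extended by $v\mapsto z$ fits. Call $y$ \textit{heavy} for $v$ if $|C_v(y)|\ge\beta n$. Call it \textit{bad} for $v$ if it is not heavy although $y|_S$ fits for every $S\in L_v$. The set $C_v(y)$ does not depend on row $\tau(v)$ of the box, but if $y$ is bad, then all $t$ entries of that row lie in $C_v(y)$. So each $y$ is bad with probability at most $\beta^t$.

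The proportion $b_v$ of maps that are bad for $v$ depends only on the box and the type of $v$. The sum of these proportions over the types has expectation at most $M\beta^t$. By Corollary \ref{count}, the box is full with probability at least $P$. Therefore we can fix a full box such that for every $v$,
\[b_v\le M\beta^{2D}/P=\big(\beta/(4D)\big)^D<\theta^D.\]

We now define an injective map $\phi$ on longer and longer initial segments $I$ of $V(\cF)$, keeping two properties.
\begin{itemize}
\item[(a)] The restriction of $\phi$ to every face inside $I$ fits.
\item[(b)] For every $u\notin I$, among the maps $N_u\to V$ that agree with $\phi$ on $N_u\cap I$, the proportion that are bad for $u$ is less than $\theta^{|N_u\setminus I|}$.
\end{itemize}
Both hold for $I=\emptyset$. Let $v$ be the first vertex outside $I$. Then $N_v\subseteq I$, so by (b) the map $y=\phi|_{N_v}$ is not bad for $v$, and by (a) it is heavy. Every choice of $\phi(v)$ in $C_v(y)$ preserves (a). By Markov's inequality, for each of the at most $D$ later neighbors $u$ of $v$, fewer than $\theta n$ choices violate (b). For the other vertices $u$, condition (b) does not change. Thus at least $\beta n-D\theta n\ge m$ choices preserve both properties, and one of them has not been used yet. At the end, (a) shows that $\phi$ is an embedding of $\cF$.
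\end{proof}

The bound on Ramsey numbers stated after Theorem \ref{sparse} follows by taking $\cH=K_h^k$ and $\gamma=1/(qR^h)$, as in the proof of Theorem \ref{erdos}.

\section{Concluding remarks}

Theorem \ref{main} has the right dependence on $n$, but we have not determined the dependence on $\gamma$. Random $k$-graphs only rule out blow-ups whose order exceeds a constant multiple of $(\log n/\log(1/\gamma))^{1/(k-1)}$. For graphs, a better dependence on $\gamma$ than ours is known; see for example \cite{flw,ghw}. Our loss comes from the division by $\gamma$ in Theorem \ref{entropy}.

Theorem \ref{erdos} says nothing about $\alpha=0$. In particular, it does not decide whether there is a jump at $0$ for $k=3$. That depends on the growth of the $2$-color Ramsey number of complete $3$-graphs.

Finally, Theorem \ref{entropy} uses nothing about $\cK$ except its density and the entropy of its trace. Suppose that an $h$-graph of positive density has $\exp(O(t^a))$ possible traces on $t$-boxes, for some real $a\ge2$. Then Theorem \ref{entropy} and \eqref{repeat} show that it contains $K_h^h(t)$ with $t=\Omega((\log n)^{1/(a-1)})$.

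\end{document}
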